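\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Hb}{\mathbb H}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ga}{\gamma}
\newcommand{\Int}{\operatorname{Int}}

\begin{document}

\title[Crystallization of fully packed loops]{Entropy-driven crystallization
in the fully packed loop model for every loop weight $n>2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the fully packed loop $O(n)$ model on the hexagonal lattice has
crystalline long-range order for every $n>2$, which is the whole range
predicted by Baxter's solution. We construct three mutually singular periodic
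Gibbs measures, cyclically permuted by translations, under which the height
function of the complementary dimer covering has bounded fluctuations. Order
was previously known only for sufficiently large $n$. The proof rests on a
Peierls sum that is finite without being small: the expected number of loops
around a face is at most $n/\sqrt{n^2-4}$. We also give an explicit Gaussian
bound on the tails of the height.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}

A {\em fully packed configuration} on the hexagonal lattice is a set of edges
that contains exactly two of the three edges at each vertex. Its finite
components are cycles, called {\em loops}. In the fully packed loop model, each
loop carries a weight $n>0$. The loop $O(n)$ model, which allows empty vertices
and gives each edge a weight $x$, reduces to this model at $x=\infty$. The case
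$n=1$ is the dimer model, and the case $n=2$ describes the ground states of the
three-state Potts antiferromagnet on the kagome lattice.

Baxter \cite{Bax70} computed the free energy by a nonrigorous Bethe ansatz and
found a singularity at $n=2$; see also \cite{Res91,BN94,KGN96}. On this basis
the model is expected to be critical for $n\le2$, and for $n>2$ to form a
crystal whose unit cell contains three hexagons. Guo, Bl\"ote and Wu
\cite{GBW00} found numerically that the crystal survives down to a finite value
of $x$.

Duminil-Copin, Peled, Samotij and Spinka \cite{DPSS17} proved that the crystal
exists when $n$ and $nx^6$ exceed a large constant. To our knowledge this is
the only range in which order has been established, at any value of $x$. Here
we prove that the fully packed model is ordered for all $n>2$.

The order is caused by entropy alone. For integer $n$, paint each loop in one of
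$n$ colors. The model then becomes the uniform measure on painted
configurations. The number of paintings is largest when all loops are hexagons,
and there are three ways to cover the vertices by disjoint hexagons. For large
$n$ a typical configuration is close to one of these three. For $n$ close to
$2$ no such description is expected to hold, since the model should look
critical up to a very large scale.

Koteck\'y, Sokal and Swart \cite{KSS14} faced the same lack of a small parameter
for the Potts antiferromagnet on plane quadrangulations. They rewrote the
coloring model as a gas of circuits on a cubic graph, and observed that the
Peierls sum only has to be {\em finite} in order to produce several Gibbs
measures. They also used the fact that, once the positions of one color are
frozen, the clusters of the other two colors can be resampled independently. We
use both ideas. We pass from loops to three-colorings of the edges and freeze
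each of the three colors in turn. This gives three identities, whose sum shows
that the Peierls sum is finite.

\subsection{Statement of the results}\label{S:results}

Let $\Hb$ be the hexagonal lattice and $\T$ the set of its faces. Two faces are
adjacent if they share an edge, and $B_r(x)$ is the ball of radius $r$ around
$x$ in the resulting triangular lattice. Fix a proper coloring
$c\colon\T\to\Z/3\Z$. Every translation of $\Hb$ adds a constant to $c$. Those
that preserve $c$ form a subgroup $\Gamma$ of index three.

Let $\om$ be a fully packed configuration. The edges not in $\om$ are called
{\em dimers}. The {\em dimer height} $D\colon\T\to\Z$ is defined by requiring,
for adjacent faces with $c(y)=c(x)+1$, that
\begin{equation}\label{E:D}
D(y)-D(x)=\begin{cases}
 1&\text{if the common edge of $x$ and $y$ is in $\om$,}\\
 -2&\text{if it is a dimer.}\end{cases}
\end{equation}
These increments add up to zero around each vertex. We always normalize $D$ so
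that $D\equiv c\pmod 3$, which determines it up to a constant in $3\Z$. We will
detect order with the local observable
\[
O_r(x):=\exp\Bigg(\frac{2\pi \mathrm i}{3}\,\frac1{|B_r(x)|}
   \sum_{y\in B_r(x)}\big(D(y)-D(x)\big)\Bigg).
\]
Its definition is covariant under all translations of $\Hb$.

For a finite set $E$ of edges, let $L_E(\om)$ be the number of loops that
contain an edge of $E$. Infinite paths are not counted. A probability measure on
fully packed configurations is a {\em Gibbs measure} if, for every finite $E$,
the conditional law of $\om$ given its restriction to the complement of $E$ is
proportional to $n^{L_E(\om)}$. Throughout the paper we write
\[
n=2\cosh\la,\qquad \la>0 .
\]

\begin{theorem}{\bf(Gibbs state multiplicity and crystalline order)}
\label{T:main}
For every $n>2$, the fully packed loop model has Gibbs measures $\mu_k$,
$k\in\Z/3\Z$, with the following properties.
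\begin{itemize}
\item[(a)] They are $\Gamma$-invariant and mutually singular, and a translation
that adds $1$ to $c$ maps $\mu_k$ to $\mu_{k+1}$.
\item[(b)] For all faces $x,y$ and all $t\ge0$,
\[
\mu_k\big(|D(x)-D(y)|\ge t\big)\le12\,e^{4\la/3-\la t^2/8}.
\]
\item[(c)] There is an $r<\infty$ such that, for all $k$ and all faces $x$,
\[
\operatorname{Re}\Big(e^{-\frac{2\pi \mathrm i}3(k+\frac12-c(x))}
 \int O_r(x)\,d\mu_k\Big)\ge\tfrac13 .
\]
\end{itemize}
\end{theorem}

{\bf Remarks.}
1. Part (b) is an essential part of the statement. For every $n$ there are
steeply tilted periodic configurations that admit no finite modification, and
their Dirac measures are Gibbs measures for a trivial reason. Part (b) excludes
these. For comparison, at $n=1$ no $\Gamma$-invariant Gibbs measure has bounded
height fluctuations \cite{KOS06,She05}.

2. Part (c) says that the expectation of a local observable takes three
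different values on the three classes of faces. The radius $r$ depends on $n$.

\medskip

The theorem comes from estimates in finite volume. Let $\om^0$ consist of the
hexagons around all faces with $c=0$. A {\em domain} is a finite set
$\La\subset\T$ such that $\T\setminus\La$ is connected and no face outside $\La$
with $c=0$ is adjacent to $\La$. An example is a ball together with the adjacent
faces that have $c=0$. Let $E(\La)$ be the set of edges that border a face of
$\La$, and let $\Omega_\La$ be the set of fully packed configurations that agree
with $\om^0$ outside $E(\La)$. Let $P_\La$ be the probability measure on
$\Omega_\La$ proportional to $n^{L_{E(\La)}}$. On $\Omega_\La$ we normalize $D$
to equal $0,1,-1$ on the faces outside $\La$ with $c=0,1,2$, respectively.

\begin{theorem}{\bf(Quantitative bounds in finite volume)}\label{T:finite}
For every $n>2$, every domain $\La$ and every $x\in\La$:
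\begin{itemize}
\item[(a)] $\displaystyle\sum_{\ga\text{ surrounds }x}
 P_\La(\ga\text{ is a loop of }\om)\le\coth\la=\frac{n}{\sqrt{n^2-4}}$.
\item[(b)] $P_\La\big(|D(x)|\ge t\big)\le2\,e^{4\la/3-\la t^2/2}$ for all
$t\ge0$.
\end{itemize}
\end{theorem}

Integrating (b) shows that $D(x)^2$ has expectation at most $3+4/\la$. As
$n\downarrow2$, this is of order $(n-2)^{-1/2}$.

\subsection{Discussion}

In \cite{KSS14} the Peierls sum is estimated term by term: a contour of length
$L$ has probability at most $2^{1-L}$, and the number of contours grows more
slowly than $2^L$. We have no useful bound for a single contour, and we estimate
the whole sum at once. The observation that a finite sum is enough is credited
in \cite{KSS14} to Durrett \cite{Dur88}, and the resampling of two colors goes
back to Wang, Swendsen and Koteck\'y \cite{WSK89}. Our last step differs from
that of \cite{KSS14}. Where they condition on a large uniformly colored block,
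we average the height over a large block. That bounded fluctuations of a height
force a broken translation symmetry is a known principle; see
\cite{AGL01,CPST21}.

The other important precedent is the proof by Ray and Spinka \cite{RS20} that
the planar random-cluster transition is discontinuous for $q>4$; see also
Glazman and Peled \cite{GP23}. Through the correspondence of \cite{BKW76}, the
six-vertex height can be written as a sum over loops with an upward bias, and
also as a sum over loops with a downward bias. Ray and Spinka play one
description against the other. In our setting there are three heights with a
constant sum, and all three have an upward bias. The resulting argument uses no
correlation inequality. This matters because the positive association known for
the loop $O(n)$ model with $n\ge1$ and $nx^2\le1$ \cite{DGPS21} does not reach
$x=\infty$. The weighted coloring model is Baxter's \cite{Bax70}, and its
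vector-valued height appears in \cite{HR92,KGN96}.

Most rigorous work on the loop $O(n)$ model concerns the size of the loops; see
\cite{PS19,GHZ25} and the references there. Crystalline order is a separate
question. For small $x$, for instance, the loops are small and there is no
order. The recent proofs of exponential decay for the spin $O(n)$ model
\cite{OAI26,DHY26} concern a different measure and do not address this question.

\subsection{Some further open problems}

Our method leaves the following questions open.

\smallskip
1) Prove order for all $n>2$ and all large finite $x$. We treat only $x=\infty$.
An empty vertex makes $D$ multivalued, and our basic identity is then lost.

\smallskip
2) Prove that $P_\La$ converges as $\La\uparrow\T$, and that the limit is a
single pure phase without infinite paths. We obtain $\mu_k$ by conditioning a
subsequential limit of averages, and we prove none of these statements.

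\smallskip
3) Show that the boundary terms $g_i$ in \eqref{E:identity} below vanish as
$\La\uparrow\T$. We expect that the limiting law of the height $h(x)$ is exactly
proportional to $e^{-\la|z|^2}$ on its set of possible values.

\subsection{Plan of this paper}

Section~\ref{S:structure} introduces three families of contours, states five
lemmas and deduces the theorems from them. Section~\ref{S:peierls} shows that
the Peierls sum is finite, Section~\ref{S:gauss} proves the Gaussian bound, and
Section~\ref{S:gibbs} verifies that the limit measures are Gibbs measures. Three
standard facts are collected in the Appendix.

\section{Main structure of the proofs}\label{S:structure}

\subsection{Contour model}

Let $e_0,e_1,e_2$ be the standard basis of $\R^3$, with indices taken modulo
$3$. A {\em height function} is a map $h=(h_0,h_1,h_2)\colon\T\to\Z^3$ such that
\begin{equation}\label{E:sum}
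h_0(x)+h_1(x)+h_2(x)=1\qquad(x\in\T)
\end{equation}
and such that, for adjacent faces with $c(y)=c(x)+1$,
\begin{equation}\label{E:steps}
h(y)-h(x)\in\{e_1-e_0,\ e_2-e_1,\ e_0-e_2\}.
\end{equation}
Exactly one coordinate of $h$ is unchanged across each edge of $\Hb$, and we
label the edge with the index of that coordinate. The three increments around a
vertex add up to zero, so each of the vectors in \eqref{E:steps} occurs once.
Hence the labels form a proper three-coloring of the edges. For each $i$, the
set $\om_i$ of edges across which $h_i$ changes is a fully packed configuration.

The three increments around a vertex can occur in two cyclic orders.
Accordingly, the values of $h$ on its three faces are either
$z+e_0,z+e_1,z+e_2$ or $z-e_0,z-e_1,z-e_2$, for some $z\in\Z^3$. We call the
vertex {\em positive} in the first case and {\em negative} in the second. The
following observation is the reason why the three coordinates behave alike:
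\begin{equation}\label{E:type}
\begin{gathered}
\text{for {\em each} $i$, a vertex is negative if and only if}\\
\text{$h_i$ takes its larger value on two of the three faces there.}
\end{gathered}
\end{equation}

The height function $h^0(x):=e_{c(x)}$ has no negative vertex. For a domain
$\La$, let $\mathcal H_\La$ be the finite set of height functions that equal
$h^0$ outside $\La$. Define a probability measure on $\mathcal H_\La$ by
\begin{equation}\label{E:Q}
Q_\La(h):=\frac1{Z_\La}
 \exp\Big(-\frac\la3\,\#\{\text{negative vertices of }h\}\Big),
\end{equation}
and write $\E_\La$ for its expectation.

Let $h\in\mathcal H_\La$. Far from $\La$, the configuration $\om_i$ consists of
the hexagons around the faces with $c=i$. So all components of $\om_i$ are
cycles, and we call them {\em $i$-contours}. We write $\Int\ga$ for the set of
faces surrounded by $\ga$. The function $h_i$ is constant along each side of an
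$i$-contour $\ga$. The {\em sign} $s(\ga)\in\{-1,1\}$ is the inner value minus
the outer value. We call $\ga$ {\em free} if $\Int\ga\subseteq\La$, and
{\em pinned} otherwise.

Let $N_i(x)$ be the number of free $i$-contours that surround $x$, and let
$S_i(x)$ be the sum of their signs. Let $g_i(x)$ be the sum of the signs of the
pinned $i$-contours that surround $x$. A distant face with $c\ne i$ has $h_i=0$
and is surrounded by no $i$-contour. Therefore
\begin{equation}\label{E:split}
h_i(x)=g_i(x)+S_i(x).
\end{equation}
Finally, put $\alpha_i:=2e_i-e_{i+1}-e_{i+2}$.

\subsection{The basic lemmas}

Summing out the signs of one family of contours gives back the loop model.

\begin{lemma}{\bf(The loop model as a marginal)}\label{L:marginal}
Under $Q_\La$, the configuration $\om_0$ has law $P_\La$, and its dimer height
is $D=h_1-h_2$. The number of its loops that surround a face $x\in\La$ is
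$N_0(x)$.
\end{lemma}

The next lemma describes what happens when the edges with label $i$ are frozen.
The bias has the same direction for all three values of $i$.

\begin{lemma}{\bf(Independent signs)}\label{L:signs}
For each $i$ there is a partition $\mathcal F_i$ of $\mathcal H_\La$ such that
$\om_i$, $g_i$ and $h-\frac12S_i\alpha_i$ are constant on each class.
Conditionally on the class, the signs of the free $i$-contours are independent,
and each equals $\pm1$ with probability $e^{\pm\la}/n$.
\end{lemma}

Each free contour around $x$ thus raises one coordinate of $h(x)$ on average.
By \eqref{E:sum} the three coordinates cannot all be large, so there cannot be
many such contours.

\begin{lemma}{\bf(Finite Peierls sum)}\label{L:peierls}
For every domain $\La$ and every face $x$ we have $g_i(x)\in\{0,1\}$ and
\begin{equation}\label{E:identity}
\tanh\la\,\sum_{i=0}^2\E_\La N_i(x)+\sum_{i=0}^2\E_\La g_i(x)=1 .
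\end{equation}
\end{lemma}

By \eqref{E:split} this already gives $\E_\La|D(x)|\le\coth\la$, which is the
only estimate needed for parts (a) and (c) of Theorem~\ref{T:main}. The same
idea, applied to exponential moments, gives the tails.

\begin{lemma}{\bf(Gaussian bound)}\label{L:gauss}
For every domain $\La$, every face $x$ and every $u\in\R$,
\[
\E_\La\,e^{u(h_1(x)-h_2(x))}\le\exp\Big(\frac{u^2}{2\la}+\frac{4\la}3\Big).
\]
\end{lemma}

The weight $n^{L_E}$ is not a continuous function of $\om$, so passing to
infinite volume requires an argument.

\begin{lemma}{\bf(Periodic limits are Gibbs measures)}\label{L:gibbs}
Let each $\nu_m$ be a convex combination of measures $P_\La$. Assume that every
face belongs to all the domains used in $\nu_m$ once $m$ is large. If $\nu_m$
converges weakly to a $\Gamma$-invariant measure $\nu$, then $\nu$ is a Gibbs
measure.
\end{lemma}

\subsection{Proof of the main theorems, given the basic lemmas}

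\begin{proof}[Proof of Theorem~\ref{T:finite}]
By Lemma~\ref{L:marginal}, the sum in (a) equals $\E_\La N_0(x)$. All terms in
\eqref{E:identity} are nonnegative, so this is at most $\coth\la$. Part (b)
follows from Lemma~\ref{L:gauss} with $u=\pm\la t$ and Markov's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Let $\La_m$ be a domain that contains all faces within Euclidean distance $2m$
of the origin. Let $\nu_m$ be the average of $P_{\La_m+v}$ over all
$v\in\Gamma$ with $|v|\le m$. We regard it as a law of the normalized height
$D$, of which $\om$ is a continuous function. By Theorem~\ref{T:finite}(b) these
laws are tight. Let $\nu$ be a subsequential limit. Under $\nu$ the field $D$ is
$\Gamma$-invariant in law, satisfies $D\equiv c\pmod3$, and obeys
\begin{equation}\label{E:tail}
\nu\big(|D(x)|\ge t\big)\le2\,e^{4\la/3-\la t^2/2}\qquad(x\in\T,\ t\ge0).
\end{equation}
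By Lemma~\ref{L:gibbs}, the law of $\om$ under $\nu$ is a Gibbs measure.

Apply the ergodic theorem on each of the three classes of faces. It shows that
almost surely the limit
\[
M:=\lim_{r\to\infty}\frac1{|B_r(x)|}\sum_{y\in B_r(x)}D(y)
\]
exists for every $x$ and does not depend on $x$. We consider $M$ modulo $3$. It
is then a function of $\om$ alone, and it has two properties.

First, $M$ is unaffected by changing finitely many edges of $\om$, because such
a change alters a suitably normalized $D$ on finitely many faces only. Hence
conditioning on an event defined by $M$ preserves the Gibbs property.

Second, let $\tau$ be a translation that adds $1$ to $c$. The height of the
translated configuration, normalized to be congruent to $c$, is
$D\circ\tau^{-1}+1$. Therefore
\begin{equation}\label{E:shift}
M(\tau\om)=M(\om)+1\pmod3 .
\end{equation}
In the same way, $M$ is invariant under $\Gamma$.

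Let $A_k$ be the event that $M\in[k,k+1)$ modulo $3$. Choose $j$ with
$\nu(A_j)\ge\frac13$. Let $\mu_j$ be the law of $\om$ under
$\nu(\,\cdot\mid A_j)$, and let $\mu_{j+1}$ and $\mu_{j+2}$ be its images under
$\tau$ and $\tau^2$. These are $\Gamma$-invariant Gibbs measures, and
$\mu_k(A_k)=1$ by \eqref{E:shift}. Since $\tau^3\in\Gamma$, this proves (a).

If $|D(x)-D(y)|\ge t$, then $|D(x)|\ge t/2$ or $|D(y)|\ge t/2$. So (b) follows
from \eqref{E:tail}, with a factor $3$ for the conditioning.

Finally, $O_r(x)$ converges almost surely to
$e^{\frac{2\pi\mathrm i}3(M-c(x))}$. On $A_k$, the argument of this limit is
within $\pi/3$ of $\frac{2\pi}3(k+\frac12-c(x))$. By bounded convergence, the
left-hand side in (c) has a limit that is at least $\cos(\pi/3)=\frac12$. By
$\Gamma$-invariance there are only nine pairs $(k,x)$ to consider, so one value
of $r$ works for all of them.
\end{proof}

\section{The Peierls sum}\label{S:peierls}

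In this section we prove Lemmas~\ref{L:marginal}--\ref{L:peierls}.

\subsection{The weight of a contour}

Fix $i$, and let $\ga$ be an $i$-contour of length $|\ga|$. By \eqref{E:type}, a
vertex of $\ga$ is negative precisely when two of its faces lie on the higher
side of $\ga$. By Lemma~\ref{A:turn}, the number of negative vertices on $\ga$
is therefore $\frac12|\ga|-3s(\ga)$. Every vertex lies on exactly one
$i$-contour. So for each of the three values of $i$,
\begin{equation}\label{E:product}
Q_\La(h)=\frac1{Z_\La}\prod_{i\text{-contours }\ga}
   e^{-\la|\ga|/6}\,e^{\la s(\ga)} .
\end{equation}
All but finitely many of these contours are hexagons of sign $+1$, which
contribute a factor $1$.

\begin{proof}[Proof of Lemma~\ref{L:marginal}]
If $h\in\mathcal H_\La$, then $\om_0\in\Omega_\La$. Comparing \eqref{E:steps}
with \eqref{E:D} shows that $h_1-h_2$ is the normalized dimer height of $\om_0$.

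Now let $\om\in\Omega_\La$. A face outside $\La$ with $c=0$ is not adjacent to
$\La$, so the hexagon around it is a loop of $\om$. Call these the outer
hexagons. They use every edge of $\om$ outside $E(\La)$. Any other loop $\ga$
therefore separates no two adjacent faces of $\T\setminus\La$. Since
$\T\setminus\La$ is connected and infinite, $\Int\ga\subseteq\La$. Call these
the inner loops. There are $L_{E(\La)}(\om)$ of them, and they include all loops
that surround a face of $\La$. Their total length is the number of vertices not
on an outer hexagon, which does not depend on $\om$.

Give the outer hexagons the sign $+1$ and the inner loops arbitrary signs. Let
$h_0(x)$ be the sum of the signs of the loops around $x$, and put
\[
h_1:=\tfrac12(1-h_0+D),\qquad h_2:=\tfrac12(1-h_0-D).
\]
Then $h=h^0$ outside $\La$. In the direction of increasing $c$, the increment of
$h$ is $e_2-e_1$ across a dimer, and $e_1-e_0$ or $e_0-e_2$ across an edge of
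$\om$. So $h\in\mathcal H_\La$. Every $h\in\mathcal H_\La$ with $\om_0=\om$
arises from exactly one choice of signs. Summing \eqref{E:product} with $i=0$
over these choices gives a constant times
$(e^\la+e^{-\la})^{L_{E(\La)}(\om)}$, as required.
\end{proof}

\subsection{Reversing a contour}

\begin{proof}[Proof of Lemma~\ref{L:signs}]
Let $\ga$ be a free $i$-contour of $h$ with sign $s$. We {\em reverse} it by
setting
\[
h':=h-s\,\alpha_i\,1_{\Int\ga}.
\]
We check that $h'\in\mathcal H_\La$. It equals $h^0$ outside $\La$ because $\ga$
is free, and it satisfies \eqref{E:sum} because the coordinates of $\alpha_i$
add up to zero. Its increments differ from those of $h$ only across $\ga$.
Across an edge of $\ga$, from outside to inside, the increment of $h$ is
$s(e_i-e_j)$ for some $j\ne i$. That of $h'$ is $s(e_l-e_i)$, where $l$ is the
third index. If $j=i-1$, then both $e_i-e_j$ and $e_l-e_i$ are in the list
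\eqref{E:steps}. If $j=i+1$, then both are negatives of vectors in that list. In
either case $h'$ satisfies \eqref{E:steps}.

The reversal exchanges the two labels along $\ga$. It leaves $\om_i$ unchanged,
changes the sign of $\ga$, and keeps the signs of all other $i$-contours. It
therefore preserves $g_i$. It changes $S_i$ by $-2s1_{\Int\ga}$, so it also
preserves $h-\frac12S_i\alpha_i$.

Reversals of different free $i$-contours are commuting involutions. Let
$\mathcal F_i$ be the partition into their orbits. The elements of an orbit
correspond bijectively to the choices of signs for the free $i$-contours. By
\eqref{E:product}, their probabilities are proportional to
$\prod_\ga e^{\la s(\ga)}$, the product being over these contours.
\end{proof}

\subsection{Adding the three families}

\begin{proof}[Proof of Lemma~\ref{L:peierls}]
Outside $\La$ we have $g_i=h_i=h^0_i\in\{0,1\}$. Suppose that
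$g_i(x)\notin\{0,1\}$, and let $C$ be the connected component of $x$ in
$\{y:g_i(y)=g_i(x)\}$. Then $C\subseteq\La$. Since $\Hb$ is cubic, the outer
boundary of $C$ is a cycle $\ga$. The function $g_i$ changes across every edge
of $\ga$, so $\ga$ is a pinned $i$-contour. On the other hand,
$\T\setminus\La$ is connected, infinite and disjoint from $C$, so it lies
outside $\ga$. Thus $\ga$ is free, which is a contradiction.

By Lemma~\ref{L:signs}, each free sign has conditional mean $\tanh\la$. Taking
expectations in \eqref{E:split} gives
\[
\E_\La h_i(x)=\E_\La g_i(x)+\tanh\la\;\E_\La N_i(x)\qquad(i=0,1,2).
\]
Add these three equations and use \eqref{E:sum}.
\end{proof}

\section{Gaussian tails}\label{S:gauss}

The maps $R_i$ below generate an affine reflection group, which is familiar from
exact calculations for solvable lattice models. We need only two elementary
properties of them.

\begin{proof}[Proof of Lemma~\ref{L:gauss}]
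Fix $\La$ and $x$. For $a\in\R^3$ put
\[
\Phi(a):=\E_\La e^{a\cdot h(x)},\qquad
\bar a:=\tfrac13(a_0+a_1+a_2),\qquad
b_i:=\tfrac12\,a\cdot\alpha_i=\tfrac32(a_i-\bar a).
\]
Note that $b_0+b_1+b_2=0$. Define
\[
q(a):=\bar a+\frac{|b|^2}{9\la},\qquad
R_ia:=a-2w\,e_i,\quad\text{where }w:=\la+b_i .
\]
The map $R_i$ replaces $\bar a$ by $\bar a-2w/3$ and $b_i$ by $b_i-2w$, and it
adds $w$ to the other two coordinates of $b$. Hence it changes $|b|^2$ by
$6w^2-6wb_i=6w\la$. It follows that
\begin{equation}\label{E:qinv}
q(R_ia)=q(a).
\end{equation}

Let $h^*:=h(x)-\frac12S_i(x)\alpha_i$. Its $i$-th coordinate is $g_i(x)$. By
Lemma~\ref{L:signs},
\[
\E_\La\big(e^{a\cdot h(x)}\,\big|\,\mathcal F_i\big)
 =e^{a\cdot h^*}\Big(\frac{\cosh(\la+b_i)}{\cosh\la}\Big)^{N_i(x)} .
\]
Replacing $a$ by $R_ia$ changes the sign of $\la+b_i$ and multiplies the first
factor by $e^{-2wg_i(x)}$. Since $g_i(x)\ge0$, we obtain
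\begin{equation}\label{E:reflect}
\Phi(a)\le\Phi(R_ia)\qquad\text{whenever }b_i\le-\la .
\end{equation}

Let $F:=\log\Phi-q$. By \eqref{E:sum}, $F(a)$ depends only on $b$. As
$\mathcal H_\La$ is finite, $F\to-\infty$ when $|b|\to\infty$. So $F$ attains a
maximum $F_*$. Among the maximizers, choose $a$ with $|b|$ minimal. If
$b_i<-\la$ for some $i$, then $R_ia$ is also a maximizer by \eqref{E:qinv} and
\eqref{E:reflect}, and it has a smaller value of $|b|$. Hence $b_i\ge-\la$ for
all $i$. So $b$ lies in the triangle whose corners are the permutations of
$(2\la,-\la,-\la)$, and $|b|^2\le6\la^2$.

By the Cauchy--Schwarz inequality, $\Phi(a)^2\le\Phi(2a)$. Therefore
\[
F_*=\log\Phi(a)-q(a)\le\tfrac12\big(F_*+q(2a)\big)-q(a)
 =\tfrac12F_*+\frac{|b|^2}{9\la}\le\tfrac12F_*+\frac{2\la}3 .
\]
Thus $F_*\le4\la/3$, which means that $\Phi\le e^{q+4\la/3}$ everywhere. It
remains to note that $q\big(u(e_1-e_2)\big)=u^2/(2\la)$.
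\end{proof}

\section{The Gibbs property}\label{S:gibbs}

In this section we prove Lemma~\ref{L:gibbs}. We use flips of single hexagons as
a substitute for finite energy, as Glazman and Rey \cite{GR24} do for $n=1$.

\subsection{Flips and arms}

A face $f$ is {\em flippable} if its six edges are alternately dimers and edges
of $\om$. Exchanging the two kinds gives a fully packed configuration
$\theta_f\om$. Let $\Delta_f(\om)$ be the resulting change in the number of
loops that meet $f$. If $f\in\La$, then $\theta_f$ is an involution on the
configurations in $\Omega_\La$ in which $f$ is flippable, and it multiplies
$P_\La$ by $n^{\Delta_f}$. Hence, for large $m$, the measure $\rho=\nu_m$
satisfies
\begin{equation}\label{E:balance}
\int_{\{f\text{ flippable}\}}\varphi(\theta_f\om)\,d\rho
 =\int_{\{f\text{ flippable}\}}\varphi(\om)\,n^{\Delta_f(\om)}\,d\rho
\end{equation}
for all $\varphi\ge0$. On $\Omega_\La$ a flippable face meets between one and
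three loops, so $|\Delta_f|\le2$. Passing to the limit gives
\begin{equation}\label{E:energy}
\int_{\{f\text{ flippable}\}}\varphi(\theta_f\om)\,d\nu\le n^2\int\varphi\,d\nu ,
\end{equation}
first for continuous and then for measurable $\varphi\ge0$.

If $f$ is flippable, then the six edges that leave its vertices radially belong
to $\om$. Follow $\om$ along each of them until it returns to a vertex of $f$,
if it ever does. This defines six {\em arms}. An even number of them are
infinite.

\begin{lemma}{\bf(At most two infinite arms)}\label{L:arms}
Let $\nu$ be $\Gamma$-invariant and satisfy \eqref{E:energy} for every face $f$.
Then, almost surely, no flippable face has more than two infinite arms.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{L:gibbs}, given Lemma~\ref{L:arms}]
Suppose that $f$ is flippable in $\om$ and has at most two infinite arms. In a
configuration close enough to $\om$, the finite arms are the same. The two
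remaining arms, if there are any, are either both infinite or joined to each
other. Joining them adds one loop both before and after the flip. So $\Delta_f$
is continuous at $\om$. By Lemma~\ref{L:arms}, the identity \eqref{E:balance}
therefore passes to the limit $\rho=\nu$.

Now fix a finite set $E$ of edges, and a ball $B$ that contains all faces
bordering $E$. By Lemma~\ref{A:flips}, two configurations that agree outside $E$
are joined by a sequence of flips. The sequence depends only on their
restrictions to the edges bordering $B$. Applying \eqref{E:balance} along the
sequence, we see that replacing the first restriction by the second multiplies
$\nu$ by $n$ raised to the change in $L_E$. This is the Gibbs property.
\end{proof}

\subsection{Proof of the arm lemma}

\begin{proof}[Proof of Lemma~\ref{L:arms}]
Averaging $\nu$ over the three cosets of $\Gamma$, we may assume that it is
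invariant under all translations. Let $G=G(\om)$ be the graph on $\T$ in which
two faces are joined if their common edge is a dimer. Call its components
{\em regions}. The faces on the two sides of an edge of $\om$ lie in different
regions. By Lemma~\ref{A:ends}, almost surely every region has at most two ends.

Call a face $f$ {\em pivotal} if it is flippable and is joined in $G$ to at
least two infinite components of $G-f$. A flippable face with four or more
infinite arms is pivotal. Indeed, of the two neighbors of $f$ that border the
first edge of an infinite arm, one is joined to $f$ in $G$. The faces along that
side of the arm form an infinite connected subset of $G-f$. The infinite arms cut
the outside of $f$ into sectors, each bordered by only two arms. So these
subsets occupy at least two sectors, and hence at least two components of $G-f$.

Fix a face $o$, and suppose that $\delta:=\nu(o\text{ is pivotal})>0$. We will
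derive a contradiction.

\smallskip
{\em Step 1: pivotal faces come in dense chains.}
A pivotal face separates the two ends of its region. So the pivotal faces of a
region all lie on a two-way-infinite path joining these ends, and are linearly
ordered along it. Almost surely there is no first or last one. Otherwise, if
every face of the region sent a unit mass to the extreme pivotal faces, the
mass-transport principle \eqref{E:MTP} would be violated. Thus the pivotal faces
of a region, if there are any, form a sequence $(f_l)_{l\in\Z}$. Call $f_{l-j}$
and $f_{l+j}$ the {\em $j$-partners} of $f_l$.

For two pivotal faces $f,f'$ of a region $R$, let $V(f,f')$ be the total size of
the finite components of $R-\{f,f'\}$. A given face $y$ is counted in
$V(f_l,f_{l+j})$ for at most $j+1$ values of $l$. To see this, suppose that it
is counted for $l$. Then $y$ can reach $f_l$ or $f_{l+j}$, and from there
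infinity, without visiting any $f_{l'}$ with $l'>l+j$. So it is not counted for
any such $l'$. By \eqref{E:MTP},
\[
\int 1_{\{o\text{ is pivotal}\}}
 \sum_{j\text{-partners }f'\text{ of }o}V(o,f')\,d\nu\le2(j+1)\le4j .
\]
Call a $j$-partner $f'$ of $o$ {\em close} if $V(o,f')\le4j/\delta$. The
expected number of $j$-partners of $o$ is $2\delta$. By Markov's inequality, the
expected number of close ones is at least $\delta$.

\smallskip
{\em Step 2: a flip cuts the chain.}
For any face $f$, let $K(f)$ be the union of the finite components of $G-f$ that
are joined to $f$ in $G$. This set is always finite. Fix an integer $s\ge1$, and
let
\[
X(\om):=\#\big\{f:\ s\le|K(f)|\le8s/\delta
 \text{ and $K(f)$ contains a face adjacent to }o\big\}.
\]

Let $o$ be pivotal in $\om$, with region $R$, and let $f'$ be a close
$j$-partner of $o$ with $s<j\le2s$. The flip at $o$ deletes the three edges of
$G$ at $o$ and joins $o$ to its other three neighbors, which are not in $R$. So
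in $\theta_o\om$, the set $K(f')$ is the union of the finite components of
$R-\{o,f'\}$ that are joined to $f'$. One of these components contains the $j-1$
pivotal faces between $o$ and $f'$, as well as a face adjacent to $o$. Hence
$s\le|K(f')|\le V(o,f')\le8s/\delta$, and $f'$ is counted in $X(\theta_o\om)$.
Summing over $j$ and using \eqref{E:energy}, we get
\[
\int X\,d\nu\ge n^{-2}s\,\delta .
\]

\smallskip
{\em Step 3: counting in the other direction.}
At most $6|K(f)|$ faces are adjacent to a face of $K(f)$. So \eqref{E:MTP} gives
\[
\int X\,d\nu\le\frac{48s}\delta\;\nu\big(|K(o)|\ge s\big).
\]
It follows that $\nu(|K(o)|\ge s)\ge\delta^2/(48n^2)$ for every $s$. This is
impossible, since $K(o)$ is finite.
\end{proof}

\appendix

\section{Some facts about the hexagonal lattice}

\begin{lemma}{\bf(Turning number)}\label{A:turn}
Let $\ga$ be a cycle of $\Hb$. Then $\frac12|\ga|+3$ of its vertices have exactly
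one of their three faces inside $\ga$, and the other $\frac12|\ga|-3$ have
exactly two.
\end{lemma}

\begin{proof}
Traverse $\ga$ counterclockwise. It turns by $\pi/3$ at the vertices of the
first kind and by $-\pi/3$ at the others. The total turning is $2\pi$.
\end{proof}

The next fact goes back to Thurston \cite{Thu90}.

\begin{lemma}{\bf(Connectivity under flips)}\label{A:flips}
Let $B$ be a ball of faces, and let $\om,\om'$ be fully packed configurations
that agree on all edges not bordering $B$. Then $\om$ and $\om'$ are joined by
finitely many flips at faces of $B$.
\end{lemma}

\begin{proof}
Normalize the two heights so that $D=D'$ outside $B$. If $\om\ne\om'$, we may
assume that $D>D'$ somewhere. Among the faces where $D-D'$ is maximal, choose
$f$ with $D(f)$ maximal. Suppose that $D(y)>D(f)$ for a neighbor $y$. Then
$D(y)-D(f)$ is the larger of the two values allowed by \eqref{E:D}. Hence
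$(D-D')(y)\ge(D-D')(f)$, contrary to the choice of $f$. So $f$ is a strict local
maximum of $D$. By \eqref{E:D} it is flippable, and the flip lowers $D(f)$ by
$3$. Since $D-D'$ takes values in $3\Z$, induction on $\sum|D-D'|$ finishes the
proof.
\end{proof}

Let $\nu$ be translation invariant, and let $m(x,y;\om)\ge0$ be invariant under
simultaneous translation of its three arguments. Translating each term gives the
{\em mass-transport principle}
\begin{equation}\label{E:MTP}
\int\sum_{y\in\T}m(o,y;\om)\,d\nu=\int\sum_{y\in\T}m(y,o;\om)\,d\nu .
\end{equation}
We also use the following form of the theorem of Burton and Keane
\cite{BK89,BLPS99}. It requires no finite-energy hypothesis.

\begin{lemma}{\bf(At most two ends)}\label{A:ends}
In a translation-invariant random subgraph of the triangular lattice, almost
surely every component has at most two ends. That is, deleting finitely many
vertices from a component leaves at most two infinite pieces.
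\end{lemma}

\end{document}
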